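# The quantum supergroup $GL(m|n)$ at a root of unity and coherent sheaves on Slodowy varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell\ge 3$ be odd. We prove that the category of representations of Lusztig's quantum supergroup $GL(m|n)$ at an $\ell$-th root of unity has a graded version that is derived equivalent to equivariant coherent sheaves on a smooth variety. The components of this variety are the resolved Slodowy slices at a nilpotent of Jordan type $((\ell-1)^n,1^m)$ in $\mathfrak{gl}_{m+n(\ell-1)}$. This is a theorem of Arkhipov–Bezrukavnikov–Ginzburg type for a supergroup. It covers all blocks, and in characteristic zero it needs no bound on $\ell$ in terms of $m,n$. It also holds for the algebraic supergroup $GL(m|n)$ in characteristic $\ell>\max(m,n)$.

## 1. Introduction

### 1.1. Reminder on the work of [ABG]

A quantum group at a root of unity has two geometric models. Let $G$ be a reductive group with Springer resolution $\widetilde{\mathcal N}$.

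The first model is coherent. Arkhipov, Bezrukavnikov and Ginzburg [ABG] showed that, for suitable $\ell$ above the Coxeter number, the principal block has a graded version with derived category $D^b\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathcal N})$. Achar and Riche [AR] proved the analogue for $G$ in positive characteristic.

The second model is constructible. Arkhipov and Bezrukavnikov [AB] identified equivariant coherent sheaves on $\widetilde{\mathcal N}$ with Whittaker sheaves on the dual affine flag variety. Yang [Y] deformed this to an equivalence between twisted Whittaker sheaves and representations of the mixed quantum group.

Travkin and Yang [TY] have extended the constructible model to the quantum supergroups of cotangent type, which include $GL(m|n)$. We know of no coherent model in the literature.

**Question.** What is the Springer resolution of $GL(m|n)$?

It is not the Springer resolution of the even part. For $GL(1|1)$ that is a point, while the atypical blocks have infinite homological dimension.

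### 1.2. Main theorem of this paper

The answer depends on $\ell$. Put $N=m+n(\ell-1)$, and let $S\subset\mathfrak{gl}_N$ be a transverse slice at a nilpotent $e$ of Jordan type $((\ell-1)^n,1^m)$. The reductive centralizer of $e$ is $Q=GL_m\times GL_n$, the even part of the supergroup. For a composition $d$ of $N$ with $\ell$ parts, put
$$Y_d=T^*\mathrm{Fl}_d\times_{\mathfrak{gl}_N}S .$$
The representation category $\mathcal C$ of the quantum supergroup is a direct sum of categories $\mathcal C_d$. Theorem 3.2.1 says that $\mathcal C_d$ has a graded version $\mathcal C_d^{\mathrm{gr}}$ with
$$D^b(\mathcal C_d^{\mathrm{gr}})\simeq D^b\mathrm{Coh}^{Q\times \mathbb G_m}(Y_d).$$
For example, the atypical blocks of $GL(1|1)$ correspond to $d=(1^\ell)$. In that case $Y_d$ is the minimal resolution of the $A_{\ell-1}$ surface singularity.

### 1.3. Other motivations

**1.3.1. Tensor categories and slices.** Ostrik and Utiralova [OU] study tensor categories attached to a quantum group and a nilpotent element; see also [CEO]. In characteristic $p$, semisimplification turns a Jordan block of size $p-1$ into an odd line (see [Ka]). These two ideas suggest our choice of $e$. Neither is used in the proof.

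**1.3.2. Quiver varieties.** Over $\mathbb C$, the $Y_d$ are the quiver varieties of type $A_{\ell-1}$ with framing $(m,0,\dots,0,n)$ [Ma]. Nakajima [Na] constructed a level zero action of quantum affine $\mathfrak{sl}_\ell$ on their $K$-theory. Categorical actions of this kind on coherent sheaves appear in [CKL] and [CK]. Our theorem matches such an action with translation functors.

### 1.4. Strategy of proof

We compare the two sides through categorical actions of $\widehat{\mathfrak{sl}}_\ell$, in the spirit of [Ro] and [RW]. At level zero there is no highest weight, but there is an extremal weight $w$. The category $\mathcal C_w$ is equivalent to $\mathrm{Rep}\,Q$, and $Y_w$ is a point. So each side gives a monoidal functor from the endomorphisms of $w$ in the Kac–Moody 2-category to $\mathrm{Rep}\,Q$.

The key step is Proposition 4.3.1, which says that such a functor is determined by its values on two objects. Each side is then recovered from its functor. For the supergroup we use the Barr–Beck theorem, and for coherent sheaves we use Koszul duality.

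### 1.5. Organization of the paper

Sections 2 and 3 introduce the two sides and state the theorem. Section 4 proves the uniqueness statement, and Section 5 treats the supergroup. Section 6 proves the theorem modulo Proposition 6.1.1. Section 7 constructs the action on coherent sheaves, and Section 8 proves Proposition 6.1.1.

### 1.6. Generality of our results

Let $m,n\ge1$. The field $\mathsf k$ is algebraically closed, of characteristic $p=0$ or $p>\max(m,n,2)$. We assume one of the following:

1. $q\in\mathsf k$ is a primitive $\ell$-th root of unity, with $\ell\geq3$ odd;
2. $q=1$ and $\ell=p>0$.

We do not treat even $\ell$, other supergroups, or the mixed form.

### 1.7. Conventions and notations

$\mathrm{Rep}\,Q$ denotes finite-dimensional rational representations, and $\mathrm{Tilt}\,Q$ denotes tilting modules. We put $H=Q\times\mathbb G_m$. The functor $\langle1\rangle$ raises $\mathbb G_m$-weights by one. The *defect* of a cohomology class is its degree minus its weight.

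## 2. Geometric preparation

### 2.1. Slodowy varieties

Let $W_1,W_2$ be the standard representations of the factors of $Q$, of dimensions $m_1=m$ and $m_2=n$. Write
$$\mathsf k^N=W_1\oplus (W_2\otimes\mathsf k^{\ell-1}),\qquad \mathfrak g=\mathfrak{gl}_N .$$
Let $e$ be zero on $W_1$ and regular nilpotent on $\mathsf k^{\ell-1}$. Let $\gamma$ be the cocharacter with weight $0$ on $W_1$ and weights $\ell-2,\ell-4,\dots,2-\ell$ on $\mathsf k^{\ell-1}$, for which $e$ has weight $2$.

The space $\mathfrak g$ is a sum of four spaces $\mathrm{Hom}(W_i,W_j)\otimes\mathrm{Hom}(\mathsf k^a,\mathsf k^b)$. Choosing graded complements in the second factors gives a complement to $[\mathfrak g,e]$ stable under $Q$ and $\gamma$. Let $S$ be its translate by $e$. The action $t\cdot s=t^2\mathrm{Ad}\,\gamma(t)^{-1}s$ contracts $S$ to $e$, and $GL_N\times S\to\mathfrak g$ is smooth.

Let $d=(d_1,\dots,d_L)$ be a composition of $N$, with zero parts allowed. Let $\mathrm{Fl}_d$ be the variety of flags $V_\bullet$ with $\dim V_i/V_{i-1}=d_i$. Put
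$$\tilde{\mathfrak g}_d=\{(x,V_\bullet): xV_i\subset V_i\},\qquad Y_d=\{(s,V_\bullet): s\in S,\ sV_i\subset V_{i-1}\}.$$
The variety $Y_d$ is smooth, and it is projective over $S$. We write $Y_d^0$ for its fibre over $e$.

Set
$$w=(m+n,n,\dots,n,0)\in\mathbb Z^\ell .$$
Its nonzero parts form the transpose of the Jordan type of $e$. Write $d\preceq w$ if the decreasing rearrangement of $d$ is dominated by $w$. Then $Y_d\ne\emptyset$ exactly when $d\preceq w$. The variety $Y_w$ is the single point $(e,(\ker e^i)_i)$.

### 2.2. Matrix factorizations

Give the linear functions of $x$ cohomological degree $2$. Let $t\in\mathbb G_m\subset H$ act on flags by $\gamma(t)^{-1}$ and on $x$ by $t^{-2}\mathrm{Ad}\,\gamma(t)^{-1}$. Then $\mathrm{tr}(xs)$ is an $H$-invariant function of degree $2$ on $\tilde{\mathfrak g}_d\times S$. Homogeneous $GL_N$-equivariant maps between bundles on $\tilde{\mathfrak g}_d$ have defect zero.

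A *matrix factorization* is a graded coherent sheaf on $\tilde{\mathfrak g}_d\times S$ with an endomorphism of degree $1$ whose square is $\mathrm{tr}(xs)$. Let $\mathcal D_d$ be the idempotent completion of their absolute derived category.

**Lemma 2.2.1** ([Is], [Sh]). *Restricting a locally free matrix factorization to the preimage of $Y_d$ and pushing forward to $Y_d$ gives an equivalence*
$$\Pi:\mathcal D_d\to D^b\mathrm{Coh}(Y_d).$$
*It is linear over $\mathrm{Fl}_d\times S$ and compatible with the action of $H$.*

*Proof.* We recall the argument, which works in any characteristic. The function $\mathrm{tr}(xs)$ is linear on the fibres of the vector bundle $\tilde{\mathfrak g}_d\times S\to \mathrm{Fl}_d\times S$. The corresponding section of the dual bundle vanishes transversally along $Y_d$. So all critical points lie on the zero section. Hence the Koszul factorization of the zero section, twisted by powers of an ample line bundle, generates $\mathcal D_d$.

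Its sheaf of endomorphisms is quasi-isomorphic to the Koszul resolution of $\mathcal O_{Y_d}$, and $\Pi$ sends it to a shifted line bundle. Thus $\Pi$ is fully faithful on generators and takes them to generators. ∎

The support of $\Pi M$ is the set of points of the zero section at which the fibre of $M$ is not acyclic.

## 3. Statement of the main theorem

### 3.1. The quantum supergroup

Specialize Lusztig's integral form of $U_v(\mathfrak{gl}(m|n))$ (see [EK]) at $v=q$. Let $\mathcal C$ be the category of its finite-dimensional $\mathbb Z^{m+n}$-graded weight modules, where the weight $\lambda$ has parity $\lambda_{m+1}+\dots+\lambda_{m+n}$. For $q=1$ these are the representations of the algebraic supergroup $GL(m|n)$ with this parity convention [BK].

The simple objects $\mathrm{Irr}(\lambda)$ are indexed by the dominant weights of $Q$. For any weight $\lambda$ put
$$r_a=\lambda_a+1-a\quad(1\le a\le m),\qquad s_b=-\lambda_{m+b}+b-m\quad(1\le b\le n),$$
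$$d(\lambda)_i=n+\#\{a:r_a\equiv i\}-\#\{b:s_b\equiv i\}\qquad(1\le i\le \ell),$$
where the congruences are modulo $\ell$. Then $d(\lambda)\preceq w$, since the sum of any $k$ entries is at most $m+kn$. Let $\mathcal C_d$ be the Serre subcategory generated by the $\mathrm{Irr}(\lambda)$ with $d(\lambda)=d$. We will see that $\mathcal C=\bigoplus_d\mathcal C_d$.

There is an exact monoidal functor $\mathrm{Fr}^*:\mathrm{Rep}\,Q\to\mathcal C$. The even part acts through its Frobenius morphism, and the odd generators act by zero. To check that this defines modules, it suffices to treat $W_1$ and $W_2$, since they generate $\mathrm{Rep}\,Q$ under sums, tensor products, duals and subquotients. Let $\mathbb V$ be the natural supermodule. Then $\mathrm{Fr}^*W_1$ is spanned by the $\ell$-th powers of the even basis vectors in the quantum symmetric algebra of $\mathbb V$. Likewise $\mathrm{Fr}^*W_2$ is spanned by the $\ell$-th powers of the odd basis vectors in the quantum exterior algebra.

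### 3.2. Statement

**Theorem 3.2.1.** *For every $d\in\mathbb Z^\ell$ with $d\preceq w$, there are a finite-dimensional graded algebra $B$ with an action of $Q$ and equivalences*
$$\mathcal C_d\simeq B\text{-mod}^{Q},\qquad D^b\mathrm{Coh}^{Q\times\mathbb G_m}(Y_d)\simeq D^b(B\text{-mod}^{Q\times\mathbb G_m}).$$
*Forgetting the grading gives a functor $\Phi:D^b\mathrm{Coh}^{Q\times\mathbb G_m}(Y_d)\to D^b(\mathcal C_d)$ with the following properties.*

1. *$\Phi(M\langle1\rangle[-1])\simeq\Phi(M)$, and $\bigoplus_j\mathrm{Hom}(M,M'\langle j\rangle[-j])\simeq\mathrm{Hom}(\Phi M,\Phi M')$.*
2. *Every simple object of $\mathcal C_d$ lies in the image of $\Phi$.*
3. *$\Phi(M\otimes W_j)\simeq\Phi(M)\otimes\mathrm{Fr}^*W_j$ for $j=1,2$.*

Here $B\text{-mod}^K$ denotes finite-dimensional $K$-equivariant modules. The algebra $B$ will be the opposite of the Ext algebra of a complex supported on $Y_d^0$.

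## 4. The Kac–Moody 2-category at an extremal weight

### 4.1. Recollections

For $L\ge3$, let $\mathcal U_L$ be the graded Kac–Moody 2-category of $\widehat{\mathfrak{sl}}_L$ ([KL], [Ro], [Br]). We take the polynomial $Q_{ij}(u,v)$ of each pair of adjacent colours to be a nonzero multiple of $u-v$. Rescaling crossings shows that the multiples do not matter.

The objects are the $d\in\mathbb Z^L$ with sum $N$, and we call their entries *slots*. For $i\in\mathbb Z/L$, the 1-morphism $F_i$ moves one unit from slot $i$ to slot $i+1$, and $E_i$ moves it back. A *word* is a product of these, read from right to left. We use the following facts.

- **(U1)** A 2-representation is given by functors $F_i$ with an action of the quiver Hecke algebras and adjoints $E_i$, such that the maps lifting $[E_i,F_j]=\delta_{ij}h_i$ are invertible. Every word $X$ then has a two-sided adjoint $X^*$, up to a grading shift [Br].
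- **(U2)** The 2-morphisms between two words are spanned by finitely many diagrams, decorated with dots and multiplied by monomials in bubbles of positive degree [KL, Proposition 3.11].
- **(U3)** The modified integral quantum group maps onto the split Grothendieck group of the idempotent completion of $\mathcal U_L$ ([KL, Theorem 1.1], [BE]).

Write $\mathcal U=\mathcal U_\ell$. Take the quotient of $\mathcal U(w,w)$ by all words that visit a weight $d\not\preceq w$, and let $\mathcal K$ be its additive idempotent completion. This is a graded Krull–Schmidt monoidal category. Let $K$ be its split Grothendieck ring over $\mathbb Q$, modulo grading shifts.

Put
$$Z_1=E_1E_2\cdots E_{\ell-1}E_0,\qquad Z_2=E_{\ell-1}\cdots E_2E_1E_0 .$$
Let $D_{j,r}$ be obtained from $Z_j$ by replacing each letter by its $r$-th divided power.

### 4.2. The Grothendieck ring

Let
$$A=\mathbb Q[z_1^{\pm1},\dots,z_m^{\pm1}]^{S_m}\otimes\mathbb Q[z_1'^{\pm1},\dots,z_n'^{\pm1}]^{S_n},$$
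and let $e_r$ denote the elementary symmetric functions.

**Lemma 4.2.1.**

1. *$K$ is a quotient of $A$. We have $[D_{1,r}]=e_r(z)$ and $[D_{2,r}]=\pm e_r(z')$. The classes of the adjoints are obtained by inverting the variables.*
2. *A word containing each $E_i$ exactly once, and no other letter, is zero in $\mathcal K$ unless it is $Z_1$ or $Z_2$.*
3. *For $r\le m_j$, the object $D_{j,r}$ is a direct summand of $Z_j^r$ up to a shift.*
4. *Every object of $\mathcal K$ is a summand of a sum of shifted products of $Z_1,Z_2,Z_1^*,Z_2^*$.*

*Proof.* (1) Consider the universal $\mathfrak{sl}_\ell[z^{\pm1}]$-module generated by a vector of weight $w$ and having only weights $d\preceq w$. By (U3), $K$ is a quotient of its $w$-weight space. The module is a quotient of the global Weyl module of highest weight $m\varpi_1+n\varpi_{\ell-1}$, whose highest weight space is $A$ [CP].

A word therefore maps to the element of $A$ by which it acts on the vector
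$$v_1^{\otimes m}\otimes(v_\ell^*)^{\otimes n}\ \in\ \bigotimes_a\mathbb Q^\ell[z_a^{\pm1}]\otimes\bigotimes_b(\mathbb Q^\ell)^*[z_b'^{\pm1}].$$
In any term of weight $w$, each tensor factor has returned to its initial vector. So each factor has gone round the cycle a whole number of times. The order of the letters in $Z_1$ allows this only for the first $m$ factors, and the order in $Z_2$ only for the last $n$. This gives the formulas.

(2) All $\ell$ letters must act on one factor, which forces one of the two orders. An object of class zero is zero.

(3) Number the colours $1,\dots,\ell$ in their order in $Z_j$. Let $a_{i,s}$ be the dot on the $s$-th strand of colour $i$. Consider the two shuffles between $Z_j^r$ and the word in which equal colours are grouped. They cross only distinct colours. Up to a nonzero scalar, their composite on the grouped word is
$$f=\prod_{i<i'\ \text{adjacent}}\ \prod_{s<t}(a_{i,t}-a_{i',s}).$$
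There are $\ell$ adjacent pairs, so $\deg f=\ell\binom r2$.

Composing with the inclusion and the projection of divided powers applies the longest Demazure operator in each colour. The result is the constant
$$\sum_{\sigma_1,\dots,\sigma_\ell\in S_r}(\sigma_1,\dots,\sigma_\ell)\Big(f\Big/\prod_i\prod_{s<t}(a_{i,t}-a_{i,s})\Big),$$
up to sign. Evaluate it at $a_{i,s}=t_s$, with $t_1,\dots,t_r$ distinct. A term vanishes unless all $\sigma_i$ are equal, and then it equals $1$. So the constant is $\pm r!$, which is nonzero in $\mathsf k$.

(4) By (1), the class of an indecomposable object is a linear combination of classes of products of the $D_{j,r}$ and $D_{j,r}^*$ with $r\le m_j$. The object is therefore a summand of one of these products. Now apply (3). ∎

Part (3) is a form of the imaginary Schur–Weyl duality of Kleshchev and Muth [KM].

### 4.3. Uniqueness

Call a $\mathsf k$-linear monoidal functor $\varphi:\mathcal U(w,w)\to\mathrm{Rep}\,Q$, with the grading ignored, *admissible* if:

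- (a) it kills the words that visit a weight $d\not\preceq w$;
- (b) it sends dots to nilpotent maps;
- (c) $\varphi(Z_j)\simeq W_j^*$ for $j=1,2$.

**Proposition 4.3.1.** *If $\varphi$ and $\varphi'$ are admissible, then $\varphi'\simeq\alpha\circ\varphi$ as monoidal functors, for an exact monoidal autoequivalence $\alpha$ of $\mathrm{Rep}\,Q$ with $\alpha(W_j)\simeq W_j$.*

*Proof.* By (a) and Lemma 4.2.1(4), $\varphi$ induces a functor $\mathcal K\to\mathrm{Tilt}\,Q$.

*Step I: $\varphi$ is full.* By the first fundamental theorem [DP], morphisms between tensor products of the $W_j$ and $W_j^*$ are generated by evaluations, coevaluations and flips. The adjunctions supply the first two kinds, up to nonzero scalars. Since $K$ is commutative, $Z_1Z_2\simeq Z_2Z_1$ when gradings are ignored. This supplies the flip of $W_1^*\otimes W_2^*$.

The class of $D_{j,m_j}$ is invertible, with inverse the class of its adjoint. So $\varphi(D_{j,m_j})$ is a one-dimensional summand of $(W_j^*)^{\otimes m_j}$. The image of $\varphi$ therefore contains the antisymmetrizer on $m_j$ factors. If $m_j\ge2$, its partial trace over $m_j-2$ factors is a nonzero multiple of the antisymmetrizer on two factors. So the image contains the flip of $W_j^*\otimes W_j^*$. The remaining flips are obtained by adjunction.

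*Step II: endomorphism rings.* The generating series of clockwise and anticlockwise bubbles of a given colour are mutually inverse. By (b), their images under $\varphi$ are polynomials, so they are constant. By (U2), $\varphi$ then kills all morphisms of sufficiently large degree between two given objects.

Let $Z$ be indecomposable. Its homogeneous non-invertible endomorphisms, of all degrees, span an ideal $\mathfrak m_Z$ of codimension one. The ideal $\varphi(\mathfrak m_Z)$ is spanned by nilpotent elements, so it is nilpotent. By Step I, $\varphi(Z)$ is indecomposable or zero.

*Step III: $\varphi(Z)\ne0$.* By the assumption on $p$, every indecomposable tilting module is a summand of a tensor product of the $W_j$ and $W_j^*$. So $\varphi$ is essentially surjective, and the composite
$$A\to K\to\mathbb Q\otimes K_0(\mathrm{Tilt}\,Q)\simeq A$$
is onto. A surjective endomorphism of a noetherian ring is injective. Hence $\varphi$ kills no nonzero object.

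*Step IV: $\varphi$ and $\varphi'$ have the same kernel.* Suppose that $\varphi'(f)=0$ and $\varphi(f)\ne0$. There is a nonzero tilting module $T$ such that $\varphi(f)\otimes T$ is split. For $p>0$ one takes a large Steinberg module [Ja, II.E].

By Steps I–III, the tensor ideal generated by $f$ then contains an endomorphism $g$ of an indecomposable $Z$ with $\varphi(g)=\mathrm{id}$. But $\varphi'(g)=0$ and $\varphi'(Z)\neq0$, so $g\in\mathfrak m_Z$. Then $\varphi(g)$ is nilpotent, a contradiction. The other inclusion follows by symmetry.

Thus $\varphi$ and $\varphi'$ identify the same quotient of $\mathcal K$ with $\mathrm{Tilt}\,Q$. They differ by a monoidal autoequivalence of $\mathrm{Tilt}\,Q$. This extends to $\mathrm{Rep}\,Q$, which is the abelian envelope of $\mathrm{Tilt}\,Q$ [CEOP, Proposition 7.3.1]. ∎

## 5. The categorical action on the supergroup

### 5.1. The Steinberg module

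Define a weight $\sigma$ by $r_a=1+\ell(m-a)$ and $s_b=-\ell(n-b)$. Then $d(\lambda)=w$ exactly when $\lambda\in\sigma+\ell\mathbb Z^{m+n}$. The simple module $\mathrm{St}_0$ of highest weight $\sigma$ over the even part is a Steinberg module.

For a module $M$ over the even part, let $\mathrm{Kac}(M)$ be the induced module and $\mathrm{Kac}^\vee(M)$ the coinduced module, each with top layer $M$. Put $\mathrm{St}=\mathrm{Kac}(\mathrm{St}_0)$.

**Lemma 5.1.1.** *The functor $U\mapsto\mathrm{St}\otimes\mathrm{Fr}^*U$ is an equivalence $\mathrm{Rep}\,Q\to\mathcal C_w$.*

*Proof.* The functor $U\mapsto\mathrm{St}_0\otimes\mathrm{Fr}^*U$ is an equivalence onto the Steinberg component of the even part ([Ja, II.10.5], [An]). By the tensor identity, it remains to show that $\mathrm{Kac}$ identifies this component with $\mathcal C_w$.

We use Kac's typicality criterion. If $M$ is simple of highest weight $\lambda$ and $\prod_{a,b}[r_a-s_b]_q\ne0$, then $\mathrm{Kac}(M)\to\mathrm{Kac}^\vee(M)$ is an isomorphism. Indeed, every nonzero submodule of $\mathrm{Kac}(M)$ contains the bottom layer. The product of all positive odd root vectors takes the highest vector of that layer to the highest vector of $M$, multiplied by this product and a unit. This is an identity in the integral form [Zh].

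Here $r_a-s_b\equiv1$. By exactness, $\mathrm{Kac}=\mathrm{Kac}^\vee$ on the whole Steinberg component. So $\mathrm{Kac}$ is fully faithful there, and it sends the simple objects onto the simple objects of $\mathcal C_w$.

Its image is closed under extensions. To see this, grade modules by $\lambda_1+\dots+\lambda_m$, and consider an extension of $\mathrm{Kac}(M)$ by $\mathrm{Kac}(M')$ with $M,M'$ homogeneous. If $\deg M>\deg M'$, it splits by the universal property of $\mathrm{Kac}$. If $\deg M<\deg M'$, it splits by that of $\mathrm{Kac}^\vee$. If the degrees agree, it is induced from its top layer. ∎

### 5.2. Translation functors

**Proposition 5.2.1.**

1. *$\mathcal C=\bigoplus_d\mathcal C_d$ is a 2-representation of $\mathcal U$ with nilpotent dots. The action commutes with $-\otimes\mathrm{Fr}^*U$.*
2. *The monoidal functor $\varphi$ defined by $Z(\mathrm{St})=\mathrm{St}\otimes\mathrm{Fr}^*\varphi(Z)$ is admissible.*
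3. *For each $d$ there is a finite sum $X$ of words $w\to d$ such that $X^*:\mathcal C_d\to\mathcal C_w$ is faithful.*

*Proof.* (1) The functors $\mathbb V\otimes-$ and $\mathbb V^*\otimes-$ give an action of the Heisenberg category of central charge zero. Its dot is the double braiding, or the Casimir tensor when $q=1$. The $R$-matrices with one leg in $\mathbb V$ have entries in the integral form, so they and their relations specialize to $q$.

By [BSW, Theorem A], a Heisenberg action on a locally finite abelian category gives a Kac–Moody 2-representation. The $F_i$ are the generalized eigenspaces of the dot on $\mathbb V\otimes-$, and the new dots are nilpotent.

On the subquotient of highest weight $\lambda+\varepsilon_a$ of $\mathbb V\otimes\mathrm{Verma}(\lambda)$, the eigenvalue has residue $r_a$ if $a\le m$. It has residue $s_b-1$ if $a=m+b$. So $F_i$ changes one $r_a$ from $i$ to $i+1$, or one $s_b$ from $i+1$ to $i$, and $E_i$ does the reverse. Expanding characters in Verma characters shows that the weight subcategories are the $\mathcal C_d$.

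Finally, the double braiding of $\mathbb V$ with $\mathrm{Fr}^*U$ is the identity, and for $q=1$ the Casimir tensor vanishes on $\mathbb V\otimes\mathrm{Fr}^*U$. So the action commutes with $-\otimes\mathrm{Fr}^*U$.

(2) Conditions (a) and (b) follow from (1). If $d(\lambda)=w$, then $Z_1$ sends the character of $\mathrm{Verma}(\lambda)$ to the sum of the characters of $\mathrm{Verma}(\lambda-\ell\varepsilon_a)$ over $a\le m$. So $\varphi(Z_1)$ has the character of the simple module $W_1^*$. The same argument applies to $Z_2$.

(3) Given $\lambda$, choose a dominant $\mu$ with $\mu_m\ge n$, $\mu_{m+n}\ge0$ and $\lambda+\mu\in\sigma+\ell\mathbb Z^{m+n}$. Finitely many $\mu$ suffice for all $\lambda$.

For generic $v$, a tensor power $\mathbb V^{\otimes k}$ has a singular vector of weight $\mu$ [BKK]. After rescaling, it specializes to a nonzero singular vector. So $\mathbb V^{\otimes k}\otimes\mathrm{Irr}(\lambda)$ has the composition factor $\mathrm{Irr}(\lambda+\mu)\in\mathcal C_w$. Thus a finite sum of words $d\to w$ kills no simple object. Being exact, it is faithful. ∎

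## 6. Proof of Theorem 3.2.1 modulo Proposition 6.1.1

### 6.1. The geometric input

For a sum $X$ of words $w\to d$, the adjunction makes $X^*X$ an algebra in $\mathcal U(w,w)$.

**Proposition 6.1.1.** *There are an admissible functor $\varphi'$ and objects $P_X\in D^b\mathrm{Coh}^H(Y_d)$, additive in $X$ and supported on $Y^0_d$, with the following properties.*

1. *The non-equivariant Ext algebra $\mathrm{Ext}^\bullet(P_X,P_X)^{\mathrm{op}}$ is isomorphic to $\varphi'(X^*X)$ as an algebra in $\mathrm{Rep}\,Q$.*
2. *This algebra is concentrated in defect zero.*
3. *For some $X$, the object $P_X$ generates $D^b_{Y_d^0}\mathrm{Coh}(Y_d)$ as a thick subcategory.*

### 6.2. Koszul duality

**Lemma 6.2.1.** *Let $P=P_X$ satisfy (2) and (3), and put $B=\mathrm{Ext}^\bullet(P,P)^{\mathrm{op}}$. Then $R\mathrm{Hom}(P,-)$ induces an equivalence $D^b\mathrm{Coh}^H(Y_d)\simeq D^b(B\text{-mod}^H)$. It commutes with tensoring by $\mathrm{Rep}\,Q$ and takes $\langle1\rangle[-1]$ to the grading shift.*

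*Proof.* We work with $\infty$-categories. Let $\mathbf D^K=\mathrm{QCoh}(Y_d/K)$, and let $\mathbf D^K_0$ be the subcategory of objects supported on $Y_d^0$. Non-equivariantly, $P$ is a compact generator of $\mathbf D_0$. So $R\mathrm{Hom}(P,-)$ identifies $\mathbf D_0^H$ with modules over $R\mathrm{End}(P)^{\mathrm{op}}$ in $\mathrm{QCoh}(BH)$.

Regrading complexes by defect is a monoidal autoequivalence of $\mathrm{QCoh}(BH)$. By (2), it turns this algebra into the ordinary algebra $B$. Hence the objects $M\in\mathbf D_0^H$ with $R\mathrm{Hom}(P,M)$ finite-dimensional form $D^b(B\text{-mod}^H)$. We must show that local cohomology $R\Gamma_{Y_d^0}$ identifies $D^b\mathrm{Coh}^H(Y_d)$ with this subcategory.

First replace $H$ by $\mathbb G_m$. Choose an $H$-equivariant vector bundle $T$ generating $D^b\mathrm{Coh}(Y_d)$. Call $M\in\mathbf D^{\mathbb G_m}$ *bounded* if the weights of $R\mathrm{Hom}(T,M)$ are bounded above. The coordinates on $S$ have negative weights. So coherent objects are bounded, and bounded objects are derived complete along $Y_d^0$ in $\mathbf D^{\mathbb G_m}$. Local cohomology is an equivalence from the complete objects to $\mathbf D_0^{\mathbb G_m}$ [DG].

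If $M$ is coherent, then $R\mathrm{Hom}(P,M)$ is finite-dimensional because $Y^0_d$ is proper. Conversely, let $M$ be complete with $R\mathrm{Hom}(P,M)$ finite-dimensional. By (3), the complete graded $\mathcal O(S)$-module $R\mathrm{Hom}(T,M)$ has finite-dimensional derived fibre at $e$. It is perfect by Nakayama's lemma, so $M$ is coherent.

Finally, $\mathbf D^H$ is the category of comodules over the comonad $\mathrm{act}_*\mathrm{pr}^*$ of the $Q$-action on $\mathbf D^{\mathbb G_m}$. This comonad preserves bounded objects and commutes with local cohomology. Local cohomology is fully faithful on bounded objects, so it identifies equivariant structures on $M$ with those on $R\Gamma_{Y^0_d}M$. The statement for $H$ follows. ∎

### 6.3. Proof of the theorem

Choose $X$ large enough for both Proposition 5.2.1(3) and Proposition 6.1.1(3). The functor $X^*:\mathcal C_d\to\mathcal C_w\simeq\mathrm{Rep}\,Q$ is exact and faithful, with left adjoint $X$. By the Barr–Beck theorem, $\mathcal C_d$ is the category of modules over $\varphi(X^*X)$ in $\mathrm{Rep}\,Q$.

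By Proposition 4.3.1, an autoequivalence $\alpha$ takes this algebra to $\varphi'(X^*X)=B$. This gives the first equivalence of the theorem. Lemma 6.2.1 gives the second.

Properties (1) and (2) hold for the forgetful functor of any finite-dimensional graded algebra in $\mathrm{Rep}\,Q$. Property (3) holds because $\alpha(W_j)\simeq W_j$. ∎

## 7. The categorical action on coherent sheaves

We construct an action of $\mathcal U_L$ for every $L\ge3$. Grading shifts of defect zero are omitted from now on.

### 7.1. The regular locus

Let $R_d$ be the ring of coefficients of monic polynomials $\chi_1(u),\dots,\chi_L(u)$ of degrees $d_1,\dots,d_L$. Adjoin a root $y$ of $\chi_i$. Moving the factor $u-y$ to $\chi_{i+1}$ makes the resulting ring a bimodule over $R_d$ and $R_{d-\varepsilon_i+\varepsilon_{i+1}}$. It defines functors $F_i$ and $E_i$.

For $i\neq0$, this is the equivariant flag 2-representation of [KL, §6]. The same formulas, read cyclically, give a 2-representation of $\mathcal U_L$. Indeed, the bimodule of a word in the $F_i$ is a quotient of a polynomial ring in the moved roots. The quiver Hecke generators act through the polynomial representation, so their relations hold. That the generators descend to the quotients involves at most two colours, as do the other conditions in (U1). These statements therefore follow from the finite type.

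Let $\mathfrak g^{\mathrm{reg}}$ be the set of cyclic matrices. A flag stable under a cyclic matrix is the same as a factorization of its characteristic polynomial. So
$$\tilde{\mathfrak g}_d^{\mathrm{reg}}=\mathfrak g^{\mathrm{reg}}\times_{\mathrm{Spec}\,R_{(N)}}\mathrm{Spec}\,R_d ,$$
and flat base change gives a 2-representation on vector bundles over these varieties.

We now **twist $F_0$ by the eigenline $\ker(x-y)$, and $E_0$ by its inverse.** The eigenline comes from a line bundle on the spectral cover, which is trivial locally on $\mathfrak g^{\mathrm{reg}}$. A change of trivialization multiplies a word by $\prod g(y)$, the product being over its strands of colour $0$. This product is symmetric, so it commutes with the quiver Hecke action. The twisted functors therefore still form a 2-representation, which is $GL_N$-equivariant and $\mathcal O(\mathfrak g)$-linear.

### 7.2. Tilting bundles

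Write $\tilde{\mathfrak g}=\tilde{\mathfrak g}_{(1^N)}$, with projections $\pi_d:\tilde{\mathfrak g}\to\tilde{\mathfrak g}_d$. All these varieties have trivial canonical bundle. Let $\pi_i$ forget $V_i$, and put $\Theta_i=\pi_i^*\pi_{i*}$.

We use the action of the extended affine braid group on $D^b\mathrm{Coh}(\tilde{\mathfrak g})$ constructed in [BR]; see [MR] for general linear groups in any characteristic. The kernel of $T_i$ is the structure sheaf of the closure of the graph of the $i$-th reflection. The functor $\theta_i$ is tensoring with $(V_i/V_{i-1})^\vee$. One has $\theta_i=T_i\theta_{i+1}T_i$, $T_i\mathcal O=\mathcal O$ and $R\Gamma\circ T_i=R\Gamma$. There are exact triangles
$$\mathrm{id}\to\Theta_i\to T_i,\qquad T_i^{-1}\to\Theta_i\to\mathrm{id}.\tag{7.1}$$

The element $\Omega=\theta_1^{-1}T_1\cdots T_{N-1}$ has length zero. On the regular locus it moves the last root to the front and twists by its eigenline. We have
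$$\theta_1=T_1\cdots T_{N-1}\Omega^{-1},\qquad\theta_N^{-1}=T_{N-1}\cdots T_1\Omega.\tag{7.2}$$
More generally, tensoring with a dominant line bundle $\mathcal O(\lambda)$ is the positive lift of a translation. In particular it is a product of the $T_i$ and $\Omega^{\pm1}$.

Let $\mathcal T$ consist of the graded summands of sums of objects $b\,\mathcal O$, where $b$ is a product of the $\Theta_i$ and $\Omega^{\pm1}$. Let $\mathcal T_d$ consist of the bundles $\mathcal E$ on $\tilde{\mathfrak g}_d$ with $\pi_d^*\mathcal E\in\mathcal T$.

The next lemma follows Bezrukavnikov and Mirković [BM]. We give the proof because we need $p<N$.

**Lemma 7.2.1.** *The objects of $\mathcal T$ are vector bundles, and their direct images under $\pi_d$ lie in $\mathcal T_d$. The category $\mathcal T_d$ has no higher Ext groups and contains a $GL_N$-equivariant generator of $D^b\mathrm{Coh}(\tilde{\mathfrak g}_d)$. The 2-representation of §7.1 restricts to the $\mathcal T_d$.*

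*Proof.* Let $T_u$ be the positive lift of an element $u$ of the extended affine Weyl group. It differs from the lift of a dominant translation by finite braids on both sides. So $R\Gamma(T_u\mathcal O)=R\Gamma(\mathcal O(\lambda))$ for some dominant $\lambda$. This is concentrated in degree zero, by the vanishing theorem [KLT] on $T^*\mathrm{Fl}$ and graded Nakayama.

By (7.1), $bT_u\mathcal O$ is an iterated extension of objects $T_{u'}\mathcal O$. The adjoint of $b$ has the same form as $b$. Hence, for $\mathcal E,\mathcal E'\in\mathcal T$ and dominant $\lambda$, both $R\mathrm{Hom}(\mathcal E,\mathcal E')$ and $R\Gamma(\mathcal E^\vee(\lambda))$ are concentrated in degree zero.

By the first triangle in (7.1), $\mathcal E(\lambda)$ is an iterated extension of objects of $\mathcal T[j]$ with $j\ge0$. So $R\Gamma(\mathcal E(\lambda))$ lies in degrees $\le0$. This also shows that $\mathcal T$ generates.

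Take $\lambda$ pulled back from a very ample bundle on $\mathrm{Fl}_d$. We find that $\pi_{d*}\mathcal E^\vee$ is a sheaf whose derived dual $\pi_{d*}\mathcal E$ lies in degrees $\le0$. So both are vector bundles. The case $d=(1^N)$ shows that $\mathcal E$ is a vector bundle.

The non-regular locus has codimension at least two, so restriction to the regular locus is fully faithful on bundles. There $\pi_d^*\pi_{d*}$ is a summand of a product of the $\Theta_i$, as for Soergel bimodules. Hence $\pi_{d*}\mathcal T\subset\mathcal T_d$.

Since $\pi_{d*}\mathcal O$ is free, every object $M$ is a summand of $\pi_{d*}\pi_d^*M$. This gives the Ext vanishing and the generation for $\mathcal T_d$. It also gives stability under pullback, direct image and twisted rotation of a single root. The $E_i$ and $F_i$ are composites of these three operations. ∎

Replace each $T_i$ by the two-term complex $[\mathrm{id}\to\Theta_i]$. A positive expression for a dominant $\lambda$ then gives a finite resolution of $\mathcal E(\lambda)$ by objects of $\mathcal T$. It is natural in $\mathcal E\in\mathcal T$, since the augmentation is the canonical one on the regular locus.

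### 7.3. Passing to the slice

A *$\mathcal T_d$-factorization* is a matrix factorization whose underlying sheaf is a summand of $\mathcal E\boxtimes\mathcal O_S$ for some $\mathcal E\in\mathcal T_d$. By the Ext vanishing, their homotopy category is a full subcategory of $\mathcal D_d$.

Let $\mathcal E$ be a generator as in Lemma 7.2.1. A sufficiently ample twist of the structure sheaf of the zero section corresponds to a module over $\mathrm{End}(\mathcal E)\otimes\mathcal O(S)$. This ring has finite global dimension. So the twist has a finite $H$-equivariant resolution by $\mathcal T_d$-factorizations, which we totalize. These twists generate $\mathcal D_d$, so $\mathcal D_d$ is the idempotent completion of the homotopy category.

The functors and 2-morphisms of §7.1 are linear over $\mathcal O(\mathfrak g\times S)$. They therefore act termwise on $\mathcal T_d$-factorizations and preserve $H$-equivariance. This makes the $\mathcal D_d$ a 2-representation of $\mathcal U_L$, in which all 2-morphisms have defect zero. The natural resolutions above show that (7.2) remains valid on matrix factorizations.

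Let $\mathbf 1\in\mathcal D_w$ be one of the equivariant objects just constructed. Then $\Pi\mathbf 1$ is a line on the point $Y_w$. For $L=\ell$, define
$$P_X=\Pi(X\mathbf 1),\qquad\varphi'(Z)=\mathrm{Ext}^\bullet(\mathbf 1,Z\mathbf 1).$$
Every object of $\mathcal D_w$ is a sum of shifts of $\mathbf 1$, so $\varphi'$ is monoidal. Proposition 6.1.1(1) holds by adjunction. By $\mathcal O(S)$-linearity, $P_X$ is supported on $Y^0_d$.

Condition (a) holds because $\mathcal D_d=0$ for $d\not\preceq w$. Condition (b) holds because dots have degree two.

## 8. Proof of Proposition 6.1.1

### 8.1. Crossing a block

Consider adjacent slots of sizes $(k,1)$, with polynomial $\chi$ and root $y$. Let $\Sigma$ be the ring $R_d$ with a variable $y'$ adjoined. Define a complex of bimodules, in degrees $-1$ and $0$, by
$$C_k=\big[\ \Sigma/(\chi(y'))\xrightarrow{\ y'-y\ }\Sigma/((y'-y)\chi(y'))\ \big].$$
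Its target has slots $(1,k)$, with root $y'$ and polynomial $(u-y)\chi(u)/(u-y')$. In degree $0$, the root $y$ enters the block before $y'$ leaves. In degree $-1$, the root $y'$ leaves first. Note that $C_1=[\mathrm{id}\to\Theta_i]$.

The following is the fork-slide relation of link homology. We check it over any field.

**Lemma 8.1.1.** *If $\pi$ merges blocks of sizes $k_1$ and $k_2$, then $\pi_*C_{k_1}C_{k_2}$ is homotopy equivalent to $C_{k_1+k_2}\pi_*$.*

*Proof.* Let $y'$ be the final root and $y'+t$ the intermediate one. The target ring acts through $\Sigma$, so we may work with $\Sigma$-modules. Put
$$a=\chi_1(y'),\quad b=\chi_2(y'),\quad c=y'-y,\quad f_1(t)=\chi_2(y'+t),\quad f_2=(t+c)f_1 .$$
Up to signs, the left side is the cone of $t+c:J(f_1)\to J(f_2)$, where
$$J(f)=\big[\Sigma[t]/(f,a)\xrightarrow{t}\Sigma[t]/(f,ta)\big].$$

Let $\delta=\deg f$. The elements $1,\dots,t^{\delta-2}$ of the source and $t,\dots,t^{\delta-1}$ of the target span a contractible, termwise split subcomplex. The quotient is
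$$\big[\Sigma/(a)\xrightarrow{-f(0)}\Sigma/(af(0))\big].$$
The map $t+c$ respects these subcomplexes. On the quotients it is the identity of $\Sigma/(a)$, and multiplication by $c$ on the other term. Its cone is therefore equivalent to $[\Sigma/(ab)\xrightarrow{c}\Sigma/(abc)]$, which is the right side. ∎

Similarly, $\pi_{i*}[\mathrm{id}\to\Theta_i]\simeq\pi_{i*}$, because the map becomes a split injection.

### 8.2. The values on $Z_1$ and $Z_2$

**Lemma 8.2.1.** *For $j=1,2$, we have $\varphi'(Z_j)\simeq W_j^*$, concentrated in defect zero.*

*Proof.* *Step I.* Compute $\pi_{w*}\theta_1\pi_w^*\mathbf 1$ in two ways. Factor $\pi_w$ through the composition $(1,m+n-1,n,\dots,n)$. The direct image of $\mathcal O$ along the first map is $\mathcal O\otimes\Lambda$, where $\Lambda$ is a nonzero trivial $Q$-module of defect zero.

The direct image of $V_1^\vee$ along the second map is the dual of the bundle of the first block. This follows from the Koszul resolution inside its projectivization, because $\Omega^j_{\mathbb P}(1)$ is acyclic for $j>0$. So the projection formula gives $\mathbf 1\otimes(\ker e)^*\otimes\Lambda$.

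Now use the first formula in (7.2). The crossings inside the first block are absorbed by $\pi_{w*}$. By Lemma 8.1.1, the other crossings become $\ell-2$ copies of $C_n$. We get $\Lambda$ tensored with a cube of dimension $\ell-2$ applied to $\mathbf 1$.

In this cube a root leaves the first block by $E_0$, crosses the blocks $\ell-1,\dots,2$, and returns. Each vertex is a word containing every $E_i$ once. By Lemma 4.2.1(2), only two vertices survive: $Z_1$ in degree $0$, and $Z_2$ in degree $2-\ell$. Cancelling $\Lambda$ in characters, we get an exact triangle of complexes of $H$-modules
$$\varphi'(Z_1)\to M\to\varphi'(Z_2)[\ell-2].\tag{8.1}$$
The cohomology of $M$ has the character of $(\ker e)^*$. That is, it consists of $W_1^*$ in defect $0$ and $W_2^*$ in defect $2-\ell$.

*Step II.* Apply the mirror image of this argument to the second formula in (7.2). Now a root leaves the last nonempty block, moves to the front, and crosses the blocks $1,\dots,\ell-2$. Each vertex contains every $F_i$ once, with $F_{\ell-1}$ applied before $F_{\ell-2}$. This excludes $Z_1^*$, so only $Z_2^*$ survives, in degree $2-\ell$.

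Hence $\varphi'(Z_2^*)[\ell-2]$ has the character of $\mathsf k^N/\ker e^{\ell-2}$, which is $W_2$ in defect $2-\ell$. This proves the lemma for $j=2$.

*Step III.* Since $W_2^*$ is simple, the second map in (8.1) is either onto or zero on cohomology. If it is onto, the lemma follows for $j=1$.

Suppose it is zero. Then the weights of $\varphi'(Z_1)$ for the maximal torus of $Q$ are exactly $-\varepsilon_1,\dots,-\varepsilon_{m+n}$. By Lemma 4.2.1, $\varphi'(D_{1,m})$ is a one-dimensional summand of $\varphi'(Z_1)^{\otimes m}$. Its weight is $-\nu$, where $\nu$ is a sum of $m$ of the $\varepsilon_a$.

In $K$ we have $[D_{1,m-1}]=[D_{1,m}][Z_1^*]$. So $\varepsilon_a-\nu$ is a weight of $\varphi'(Z_1)^{\otimes(m-1)}$ for every $a\le m+n$. All coordinates of such a weight are $\le0$. Thus $\nu$ involves all $m+n$ of the $\varepsilon_a$, a contradiction. ∎

So $\varphi'$ is admissible. By Lemma 4.2.1(4), all its values have defect zero. This proves Proposition 6.1.1(2).

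### 8.3. Generation

Let $\mathcal D_d^0\subset\mathcal D_d$ consist of the objects supported on $Y_d^0$.

**Lemma 8.3.1.** *The objects $b\,\pi_w^*\mathbf 1$, with $b$ a product of the $\Theta_i$ and $\Omega^{\pm1}$, generate $\mathcal D^0_{(1^N)}$ as a thick subcategory.*

*Proof.* The thick subcategory $\mathcal P$ that they generate is nonzero. It is stable under the $T_i$ and $\Omega^{\pm1}$, hence under dominant line bundles. Let $\mathcal G$ be a sum of such bundles that generates $D^b\mathrm{Coh}(Y_{(1^N)})$. By Thomason's theorem [Th], the thick closure of $M\otimes\mathcal G$ contains every object supported in $\mathrm{supp}\,M$. So it suffices to find $M\in\mathcal P$ whose support is the whole Springer fibre.

Let $M\in\mathcal P$ and $y\in\mathrm{supp}\,M$. Suppose that the line $\pi_i^{-1}\pi_i(y)$ lies in the Springer fibre. Then $\pi_i(y)$ lies in the support of some object $M'$. By the description of supports in §2.2, the support of a pullback is the preimage of the support. So $\mathrm{Ext}^\bullet(\pi_i^*M',\mathcal O_y)\ne0$.

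Hence $\pi_{i*}\mathcal O_y$ is nonzero, and it is supported at $\pi_i(y)$. The support of $\Theta_i\mathcal O_y$ is therefore the whole line. So the support of $\Theta_i(M\otimes\mathcal G)\in\mathcal P$ contains every line of type $i$ in the Springer fibre that meets $\mathrm{supp}\,M$.

Any two flags in the Springer fibre are joined by at most $\binom N2$ lines contained in it. Indeed, the unique gallery of a given reduced type between them is fixed by $1+e$. A unipotent automorphism of $\mathbb P^1$ with two fixed points is trivial.

Repeating the construction $\binom N2$ times and taking direct sums gives the required object. ∎

Every $M\in\mathcal D_d^0$ is a summand of $\pi_{d*}\pi_d^*M$. So the objects $\pi_{d*}b\,\pi_w^*\mathbf 1$ generate $\mathcal D_d^0$. It remains to express them through words of $\mathcal U_\ell$.

Take $L\ge N+\ell$, and extend $d$ and $w$ by zeros. Moving a root into an empty slot is a pullback, and merging a single root into a neighbouring slot is a direct image. Moving a block into an empty slot, one root at a time, gives a sum of copies of the identity. Moving a single root from slot $L$ to an empty slot $1$ gives $\Omega$. Hence $\pi_{d*}b\,\pi_w^*$ is a summand of a word of $\mathcal U_L$.

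Let $\mathbf K$ be the sum over all compositions $d'$ with $L$ parts of the rational split Grothendieck groups of $\mathcal D^0_{d'}$, modulo shifts. These categories are Krull–Schmidt. By (U3), $\mathbf K$ is a module over $\mathfrak{sl}_L[z^{\pm1}]$.

Write $\mathfrak{sl}_L[z^{\pm1}]=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u^+$ for the block decomposition $L=\ell+(L-\ell)$. The part $\mathfrak u^+$ takes units from empty slots of $w$, so it kills $[\mathbf 1]$. The part $\mathfrak u^-$ fills the extra slots, so it does not contribute to the weight $d$.

The slots $\ell,\dots,L$ of $w$ are all empty. So the loop algebra of $\mathfrak{sl}_{L-\ell+1}$ on these slots kills $[\mathbf 1]$. Its intersection with $\mathfrak l$, together with $\mathfrak{sl}_\ell[z^{\pm1}]$, spans $\mathfrak l$. By the Poincaré–Birkhoff–Witt theorem,
$$\big(U(\mathfrak{sl}_L[z^{\pm1}])\,[\mathbf 1]\big)_d=\big(U(\mathfrak{sl}_\ell[z^{\pm1}])\,[\mathbf 1]\big)_d .$$

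On weights supported in the first $\ell$ slots, this copy of $\mathfrak{sl}_\ell[z^{\pm1}]$ acts by the functors of $\mathcal U_\ell$. Indeed, their $F_0$ is the composite $F_LF_{L-1}\cdots F_\ell$ through the empty slots, and similarly for $E_0$.

So the class of any word of $\mathcal U_L$ from $w$ to $d$, applied to $\mathbf 1$, is a linear combination of classes $[X\mathbf 1]$ with $X$ a word of $\mathcal U_\ell$. Each of its indecomposable summands then occurs, up to shift, in some $X\mathbf 1$. Thus the $X\mathbf 1$ generate $\mathcal D_d^0$. This category has a single generator, so finitely many words suffice.

This proves Proposition 6.1.1(3), and completes the proof of Theorem 3.2.1. ∎

## References

[AB] S. Arkhipov, R. Bezrukavnikov, *Perverse sheaves on affine flags and Langlands dual group*, Israel J. Math. 170 (2009).

[ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).

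[An] H. H. Andersen, *The Steinberg linkage class for a reductive algebraic group*, Ark. Mat. 56 (2018).

[AR] P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, Invent. Math. 214 (2018).

[BE] J. Brundan, A. Ellis, *Super Kac–Moody 2-categories*, Proc. Lond. Math. Soc. 115 (2017).

[BK] J. Brundan, J. Kujawa, *A new proof of the Mullineux conjecture*, J. Algebraic Combin. 18 (2003).

[BKK] G. Benkart, S.-J. Kang, M. Kashiwara, *Crystal bases for the quantum superalgebra $U_q(\mathfrak{gl}(m,n))$*, J. Amer. Math. Soc. 13 (2000).

[BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).

[BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, arXiv:1101.3702.

[Br] J. Brundan, *On the definition of Kac–Moody 2-category*, Math. Ann. 364 (2016).

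[BSW] J. Brundan, A. Savage, B. Webster, *Heisenberg and Kac–Moody categorification*, arXiv:1907.11988.

[CEO] K. Coulembier, P. Etingof, V. Ostrik, *Tensor ideals of abelian type and quantum groups*, arXiv:2511.08859.

[CEOP] K. Coulembier, P. Etingof, V. Ostrik, B. Pauwels, *Monoidal abelian envelopes with a quotient property*, arXiv:2103.00094.

[CK] S. Cautis, C. Koppensteiner, *Exotic t-structures and actions of quantum affine algebras*, arXiv:1611.02777.

[CKL] S. Cautis, J. Kamnitzer, A. Licata, *Coherent sheaves on quiver varieties and categorification*, arXiv:1104.0352.

[CP] V. Chari, A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).

[DG] W. Dwyer, J. Greenlees, *Complete modules and torsion modules*, Amer. J. Math. 124 (2002).

[DP] C. De Concini, C. Procesi, *A characteristic free approach to invariant theory*, Adv. Math. 21 (1976).

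[EK] H. El Turkey, J. Kujawa, *Presenting Schur superalgebras*, Pacific J. Math. 262 (2013).

[Is] M. U. Isik, *Equivalence of the derived category of a variety with a singularity category*, Int. Math. Res. Not. (2013).

[Ja] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., Amer. Math. Soc., 2003.

[Ka] A. Kannan, *New constructions of exceptional simple Lie superalgebras with integer Cartan matrix in characteristics 3 and 5 via tensor categories*, Transform. Groups.

[KL] M. Khovanov, A. Lauda, *A categorification of quantum $\mathfrak{sl}(n)$*, Quantum Topol. 1 (2010).

[KLT] S. Kumar, N. Lauritzen, J. F. Thomsen, *Frobenius splitting of cotangent bundles of flag varieties*, Invent. Math. 136 (1999).

[KM] A. Kleshchev, R. Muth, *Imaginary Schur–Weyl duality*, Mem. Amer. Math. Soc. 245 (2017).

[Ma] A. Maffei, *Quiver varieties of type A*, Comment. Math. Helv. 80 (2005).

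[MR] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, arXiv:1501.07369.

[Na] H. Nakajima, *Quiver varieties and finite dimensional representations of quantum affine algebras*, J. Amer. Math. Soc. 14 (2001).

[OU] V. Ostrik, A. Utiralova, *A non-semisimple Witt class*, arXiv:2602.10519.

[Ro] R. Rouquier, *2-Kac–Moody algebras*, arXiv:0812.5023.

[RW] S. Riche, G. Williamson, *Tilting modules and the $p$-canonical basis*, arXiv:1512.08296.

[Sh] I. Shipman, *A geometric approach to Orlov's theorem*, Compos. Math. 148 (2012).

[Th] R. Thomason, *The classification of triangulated subcategories*, Compos. Math. 105 (1997).

[TY] R. Travkin, R. Yang, *Iwahori Gaiotto conjecture for cotangent type*, arXiv:2610.08243.

[Y] R. Yang, *Twisted Whittaker category on affine flags and the category of representations of the mixed quantum group*, Compos. Math. 160 (2024).

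[Zh] R. B. Zhang, *Finite dimensional irreducible representations of the quantum supergroup $U_q(gl(m/n))$*, J. Math. Phys. 34 (1993).
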